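\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Irregularities of distribution in negative curvature]{Irregularities of
distribution on noncompact two-point homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how evenly a discrete set can be distributed with respect to the
balls of a real, complex, quaternionic or octonionic hyperbolic space $\M$.
Let $V$ be the volume of a ball of radius $R$ and let
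\[
D_r(x)=\sum_j\chi_{B_r(x)}(x_j)-\mu(B_r(x)).
\]
We prove that, up to powers of $\log V$,
\[
\inf_{\{x_j\}}\ \sup_{x\in\M,\ r\leq R}|D_r(x)|\approx
\begin{cases}
V^{1/4} & \text{in the real hyperbolic plane,}\\
V^{1/3} & \text{in all the other spaces.}
\end{cases}
\]
We also find the sharp exponent when one set has to serve for all $R$. It is
$\frac12-\frac1{2d}$ in the real and complex spaces of real dimension $d$, and
smaller than this in the remaining ones. All these exponents lie below $1/2$,
which cannot be improved by lattice orbits or isometry invariant point
processes in real hyperbolic space.
\end{abstract}
\subjclass[2020]{11K38, 43A85, 60G55}
\keywords{Irregularities of distribution, Hyperbolic spaces, Discrepancy,
Hyperuniformity}
\maketitle

\section{Introduction}

A connected Riemannian manifold $\M$ with distance $\rho$ is two-point
homogeneous when its isometries act transitively on the pairs of points at any
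given distance. Apart from the compact examples and the Euclidean spaces,
these manifolds are, up to scaling, the rank one symmetric spaces of
noncompact type (see \cite{H}). We list them together with their root
multiplicities $(p,q)$:

\begin{itemize}
\item[(i)] the real hyperbolic space $H^n(\R)$, $n\geq2$, with
$(p,q)=(0,n-1)$;
\item[(ii)] the complex hyperbolic space $H^n(\mathbb{C})$, $n\geq2$, with
$(p,q)=(2n-2,1)$;
\item[(iii)] the quaternionic hyperbolic space $H^n(\mathbb{H})$, $n\geq2$,
with $(p,q)=(4n-4,3)$;
\item[(iv)] the octonionic hyperbolic plane $H^2(\mathbb{O})$, with
$(p,q)=(8,7)$.
\end{itemize}

From now on $\M$ is one of these spaces, scaled so that the minimum of its
sectional curvature is $-1$. We set
\[
d=p+q+1,\qquad Q=\frac p2+q.
\]
Then $d$ is the real dimension of $\M$, and the open ball $B_r(x)$ has
Riemannian measure $V(r)=\mu(B_r(x))\approx e^{Qr}$ for $r\geq1$.

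A \emph{configuration} is a locally finite sum $\nu=\sum_j\delta_{x_j}$ of
unit masses, repetitions being allowed. Its discrepancy is
\[
D_r(x)=\nu(B_r(x))-V(r).
\]
We also admit random configurations, and we define
\begin{equation}\label{Delta}
\Delta(\nu,R)=\sup_{x\in\M}\ \sup_{r\leq R}\big(\E|D_r(x)|^2\big)^{1/2}.
\end{equation}
For a deterministic configuration this is the supremum of $|D_r(x)|$. The
basic question of the theory is how small it can be.

In $\R^d$ the answer is due to J. Beck \cite{B,BC}. It is
$V^{\frac12-\frac1{2d}}$, up to a factor $(\log V)^{1/2}$, where $V=V(R)$. The
same exponent, with the number of points in place of $V$, was obtained on the
compact two-point homogeneous spaces by M. Skriganov \cite{S}. L. Brandolini,
B. Gariboldi and G. Gigante \cite{BGG} showed that two radii already force it
when $d\not\equiv1\ (\operatorname{mod}4)$. See \cite{BMS,BGGM} for single
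radii.

In the Euclidean case Beck's bound is the square root of the area of the
sphere. In negative curvature area and volume are comparable, so the analogy
suggests $V^{1/2}$, the size of the fluctuations of a Poisson process. The
known results point the same way. For lattice orbits, $V^{1/2}$ is the order of
the $\Omega$-results of Phillips and Rudnick \cite{PR}, and an essentially
matching upper bound for cocompact Fuchsian groups has been announced in
\cite{CD}. Bj\"orklund and Byl\'ehn \cite{BB} proved that every locally square
integrable, isometry invariant point process on $H^n(\R)$ satisfies
\begin{equation}\label{BB}
\limsup_{r\to+\infty}\frac{\operatorname{Var}\nu(B_r(x))}{V(r)}>0.
\end{equation}
A lower bound for infinite sets in $H^n(\R)$ was given by Magyar
\cite[Theorem 2]{Ma}. We know it only through the account in \cite{BB}, and we
have not compared its hypotheses with ours.

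Our first result shows that no bound of order $V^{1/2}$ holds for
(\ref{Delta}). The true exponent is smaller and, from $d=3$ on, it does not
depend on the space.

\begin{theorem}\label{Thm1}
Let $\alpha=1/4$ if $\M=H^2(\R)$ and $\alpha=1/3$ otherwise. There are positive
constants $c,C$, depending only on $\M$, such that the following holds for
every $R\geq2$.
\begin{itemize}
\item[i)] Every configuration, deterministic or random, satisfies
\[
\Delta(\nu,R)\geq c\,V(R)^{\alpha}.
\]
For $H^3(\R)$ and $H^2(\mathbb{C})$ the constant $c$ has to be replaced by
$cR^{-C}$.
\item[ii)] There is a random configuration with
$\Delta(\nu,R)\leq CV(R)^\alpha$, and there is a deterministic configuration
with $\Delta(\nu,R)\leq CR^{2/3}V(R)^\alpha$.
\end{itemize}
\end{theorem}

Recall that $R\approx\log V(R)$. The configurations in ii) may depend on $R$.
If one configuration has to be used for all radii, the answer changes. Set
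\[
\theta=\frac12-\frac{q}{(q+1)(p+2q)}=
\begin{cases}
\frac12-\frac1{2d} & \text{for }H^n(\R)\text{ and }H^n(\mathbb{C}),\\[2pt]
\frac12-\frac3{4(d+2)} & \text{for }H^n(\mathbb{H}),\\[2pt]
\frac12-\frac7{176} & \text{for }H^2(\mathbb{O}).
\end{cases}
\]

\begin{theorem}\label{Thm2}
\begin{itemize}
\item[i)] If $\theta'<\theta$, then no configuration, deterministic or random,
satisfies $\Delta(\nu,R)=O(V(R)^{\theta'})$ as $R\to+\infty$. In $H^n(\R)$
every configuration satisfies
\[
\limsup_{R\to+\infty}V(R)^{-\theta}\Delta(\nu,R)>0.
\]
\item[ii)] There is a deterministic configuration such that, for all
$x\in\M$ and all $r\geq2$,
\[
|D_r(x)|\leq Cr^{1/2}V(r)^{\theta}.
\]
There is also a random configuration, invariant in law under a simply
transitive group of isometries, such that $\E|D_r(x)|^2\leq CV(r)^{2\theta}$
for all $x\in\M$ and all $r\geq2$.
\end{itemize}
\end{theorem}

Thus every hyperbolic space carries a point process which is homogeneous and
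has number variance $o(V(r))$, that is, which is hyperuniform. By (\ref{BB}),
in $H^n(\R)$ it cannot be invariant under all the isometries.

All the exponents above are sharp, but some gaps of lower order remain. For
deterministic configurations there is a logarithmic gap, as in Beck's theorem.
In Theorem \ref{Thm1} the mean square order is exact except in two spaces. In
Theorem \ref{Thm2} we prove that it is exact only in the real case.

The upper bounds come from the choice of a point at infinity. Seen from there,
most of a large sphere is nearly horizontal. If $L$ points are placed on each
of a family of vertical segments, a large ball cuts about $V/L$ segments and
makes an error of size $(V/L)^{1/2}$, while a small ball can make an error of
size $L$. Balancing the two gives $V^{1/3}$. For Theorem \ref{Thm2} we refine
this with random dyadic nets, in the spirit of Beck's stratified sampling and
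of Owen's scrambling \cite{O} (see \cite{BF} for the description of such nets
by signs).

For the lower bounds, Plancherel's theorem on $\M$ is of no use, because the
boundary of a large region is not negligible. We count instead the pairs of
points that lie in flatter and flatter boxes, and at each step we control the
count with balls of a suitable radius. As in the method of Cassels and
Montgomery \cite{Mo}, the diagonal terms eventually give a contradiction.

Section 2 describes the balls in horospherical coordinates. Section 3 contains
the proof of part i) of both theorems, and Section 4 the constructions that
give part ii). Implied constants depend only on $\M$ unless otherwise stated.

\section{Noncompact two-point homogeneous spaces}

We identify $\M$ with a solvable group $S=NA$, acting on itself isometrically
by left translations (see \cite{CDKR,ADY}). Its points are $y=(n,s)$, with
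$n=(v,z)\in N=\R^p\times\R^q$ and $s\in\R$. The products are
\[
nn'=\Big(v+v',z+z'+\frac12[v,v']\Big),\qquad
(n,s)(n',s')=(n\,\delta_{e^s}n',s+s'),
\]
where $[\cdot,\cdot]$ is bilinear and skew symmetric, and
$\delta_t(v,z)=(t^{1/2}v,tz)$. We have $d\mu=e^{-Qs}dn\,ds$, and $V'(r)$ is a
constant multiple of $\sinh^{p+q}(r/2)\cosh^q(r/2)$. The distance between
$x=(n_0,\sigma)$ and $y=(n,s)$ is given by
\begin{equation}\label{dist}
4\cosh^2\frac{\rho(x,y)}2=e^{-\sigma-s}
\Big(\Big(e^\sigma+e^s+\frac{|v|^2}4\Big)^2+|z|^2\Big),\qquad(v,z)=n_0^{-1}n.
\end{equation}
Set $\|n\|=(|v|^4/16+|z|^2)^{1/2}$. Then $\|n^{-1}n'\|^{1/2}$ is a left
invariant metric on $N$ (see \cite{Cy}), whose balls of radius $t$ have measure
$ct^{2Q}$.

Fix a smooth function $\omega$, positive on $(0,2)$ and zero elsewhere, such
that $\sum_{k\in\Z}\omega(s-k)=1$. Let
\[
\Sigma=\{0\leq s\leq2\},\qquad\mu_0=\omega(s)\mu,\qquad
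\tau(s)=\frac1{c_\omega}\int_s^{+\infty}\omega(t)e^{-Qt}dt,
\]
where $c_\omega$ is chosen so that $\tau(0)=1$. For a ball $B=B_r(x)$ with
$x=(n_0,\sigma)$ we define
\[
h=h(B)=2e^{\sigma/2}\cosh\frac r2,\qquad
W_B(n)=\frac1{c_\omega}\int\chi_B(n,s)\omega(s)e^{-Qs}ds.
\]
The next lemma says that, in $\Sigma$, the ball is the region above a graph
that varies smoothly on the scale $h$.

\begin{lemma}\label{slab}
Let $B$ meet $\Sigma$. Then $1\leq h\lesssim e^r$, and
$\|n_0^{-1}n\|\leq eh$ for $(n,s)\in B\cap\Sigma$. Moreover there is a
constant $h_0$ such that the following holds when $h\geq h_0$.
\begin{itemize}
\item[i)] $W_B(n)=w(\delta_{1/h}(n_0^{-1}n))$, where $w$ belongs to a fixed
bounded subset of $C_c^\infty(N)$.
\item[ii)] For $(n,s)\in\Sigma$, the condition ``$W_B(n)>0$ and
$\tau(s)\leq W_B(n)$'' holds if $(n,s)\in B$, and it implies
$(n,s)\in\overline B$.
\item[iii)] For $2^i\geq2h_0$ there is a family $\mathcal B_i$ of balls with
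$h\approx2^i$ that has two properties. First, a subset of $N$ of diameter
$2^t\geq1$ contains the point $n_0$ of at most $2^{C(i+t)}$ of them. Second, if
$2^i\leq h(B)<2^{i+1}$, there are $B',B''\in\mathcal B_i$ with
\[
\overline{B'}\cap\Sigma\subset B\cap\Sigma\subset B'',\qquad
\mu_0(B'')-\mu_0(B')\lesssim1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{dist}) we have $|\sigma-s|\leq\rho(x,y)$. Hence
$-r\leq\sigma\leq r+2$, which gives the bounds on $h$. Let $\kappa=e^\sigma/h$
and $(v,z)=\delta_{1/h}(n_0^{-1}n)$. Then $B=\{\mathcal G<1\}$, where
\[
\mathcal G=\frac{\cosh^2(\rho(x,y)/2)}{\cosh^2(r/2)}
=e^{-s}\Big(\Big(\kappa+\frac{e^s}h+\frac{|v|^2}4\Big)^2+|z|^2\Big).
\]
In particular $\kappa\leq e$, and $\|(v,z)\|\leq e$ on $B\cap\Sigma$. Where
$\mathcal G\leq2$ and $-1\leq s\leq3$ we have
$\partial_s\mathcal G=-\mathcal G+O(1/h)$. So, for large $h$, the ball is
described in this range of $s$ by an inequality $s>\psi(v,z)$, and
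$w=\tau(\psi)$. The parameters $\kappa$ and $1/h$ are bounded, so i) follows
from the implicit function theorem. Since $\tau$ is strictly decreasing on
$[0,2]$, ii) follows as well.

For iii), replace $(n_0,h,\kappa)$ by the nearest point of a net of mesh
$2^{-Qi}$, keeping $\kappa>0$. This defines another ball, whose function
$\mathcal G'$ differs from $\mathcal G$ by $O(2^{-Qi})$ on the part of $\Sigma$
where either is at most $2$. The sets $\{\mathcal G'<1\mp C2^{-Qi}\}$ are balls
$B'$ and $B''$ with the required inclusions. Their measures $\mu_0$ differ by
$O(2^{-Qi}h^Q)$.
\end{proof}

\begin{lemma}\label{quad}
Let $\ell>0$ and let $\Lambda$ be a Euclidean translate of
$\delta_\ell(\Z^p\times\Z^q)$. At most $C(1+(h/\ell)^Q)$ points $n\in\Lambda$
satisfy $\|n_0^{-1}n\|\leq eh$. If $h\geq h_0$ and $h\gtrsim\ell$, then
\[
\Big|c_\omega\ell^Q\sum_{n\in\Lambda}W_B(n)-\mu_0(B)\Big|\lesssim
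\frac{\ell^{Q+1}}h.
\]
\end{lemma}

\begin{proof}
The first coordinates of the points $\delta_{1/h}(n_0^{-1}n)$ form a translate
of $(\ell/h)^{1/2}\Z^p$. For each of them the second coordinates form a
translate of $(\ell/h)\Z^q$. This gives the first claim. By Lemma \ref{slab}
i), Poisson summation in $z$ and then in $v$ shows that the error in the second
claim is $O_k(h^Q(\ell/h)^k)$ for every $k$.
\end{proof}

The full isometry group of $\M$ is not amenable, but $S$ is. This allows the
following reduction.

\begin{lemma}\label{invariant}
Assume that $\Delta(\nu,R)<+\infty$ for some $R>0$. Then there is a random
configuration $\nu'$, with $S$-invariant law, such that
$\Delta(\nu',r)\leq\Delta(\nu,r)$ for every $r$.
\end{lemma}

\begin{proof}
The laws of the random configurations $\nu'$ that satisfy these inequalities
form a nonempty convex set, which is preserved by $S$. It is tight for the
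vague topology, because the mean mass of each compact set is uniformly bounded
(see \cite[Chapter 4]{K}). It is also closed. Indeed, if $\nu_k\to\nu'$ in law,
then $\nu_k(B_r(x))\to\nu'(B_r(x))$ in law for all but countably many $r$.
Fatou's lemma gives the bound for these radii, and then, approximating from
below, for all radii. A solvable group that acts continuously and affinely on a
compact convex set has a fixed point (see \cite{G}).
\end{proof}

\section{Proof of the lower bounds}

In this section $\nu$ has $S$-invariant law, and we write
$\Delta(r)=\Delta(\nu,r)$. We assume that $\Delta(r)\leq V(r)/2$ for some $r$.
Then $\E\nu=\iota\mu$ with $1/2\leq\iota\leq3/2$. By invariance there is a
positive Radon measure $\Gamma$ on $S$ such that, for every bounded Borel set
$\Omega$,
\begin{equation}\label{Gamma}
\E\int_\Omega\int_{\M}f(y^{-1}y')\,d\nu(y')\,d\nu(y)=\mu(\Omega)\Gamma(f).
\end{equation}
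The terms with $y=y'$ show that $\Gamma$ gives mass at least $1/2$ to the
identity. This is the only place where the discreteness of $\nu$ is used.

By a \emph{box} we mean a set
\[
P(a_1,a_2,\eta)=\{|v|\leq a_1,\ |z|\leq a_2,\ |s|\leq\eta\},\qquad
a_1^2\leq a_2,\quad\eta\leq1.
\]
To such a box $P$ we attach the weight
\[
m_P(y)=\chi_{\{|s|\leq1\}}
\Big(1+\frac{|v|}{a_1}+\frac{|z|}{a_2}+\frac{|s|}\eta\Big)^{-2d-2}.
\]

\begin{lemma}\label{boxes}
Let $P\subset P'$ be boxes. Then
\[
1+\mu(P)\lesssim\Gamma(P)\approx\frac{\E\,\nu(P)^2}{\mu(P)},\qquad
\Gamma(P')\lesssim\frac{\mu(P')}{\mu(P)}\Gamma(P),\qquad
\Gamma(m_P)\lesssim\Gamma(P).
\]
\end{lemma}

\begin{proof}
Since $a_1^2\leq a_2$ and $\eta\leq1$, products and inverses enlarge the sides
of a box by bounded factors. Shrinking the sides of $P$ by constant factors we
obtain boxes $P_2\subset P_1$ with $P_1^{-1}P_1\subset P$ and
$P_2P_2^{-1}\subset P_1$. Take a maximal family of disjoint sets $y_iP_2$ with
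$y_i\in P'P'$. It has $O(\mu(P')/\mu(P))$ elements, and the sets $y_iP_1$ cover
$P'P'$. By (\ref{Gamma}) and Minkowski's inequality,
\[
\mu(P')\Gamma(P')\leq\E\,\nu(P'P')^2\lesssim
\Big(\frac{\mu(P')}{\mu(P)}\Big)^2\E\,\nu(P_1)^2,\qquad
\E\,\nu(P_1)^2\leq\mu(P_1)\Gamma(P).
\]
This gives the second claim. Taking $P'=P$ it also gives the first one, because
$\E\,\nu(P)^2\geq\mu(P)^2/4$. For the third, apply the second to the boxes
$P(2^ka_1,4^ka_2,\min(1,2^k\eta))$ and sum over $k$.
\end{proof}

The next lemma is the link between $\Gamma$ and the discrepancy. Balls of radius
about $\log H$ control those oscillations of $\Gamma$ which are nearly vertical
in the coordinates
\[
\widetilde y=(\delta_{1/H}n,s)\in\R^d.
\]
Note that $y\mapsto\widetilde y$ is an automorphism of $S$.

\begin{lemma}\label{band}
There are positive constants $c_0,c_1,H_*$ and an integer $k_0$ with the
following property. Let $H\geq H_*$, $0<\eta\leq1$ and
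$P=P(H^{1/2}\eta,H\eta,\eta)$. Let $G$ be a function on $\R^d$ whose Fourier
transform is smooth, is supported in
$\{(\xi',\xi_d):|\xi'|\leq c_0,\ 1\leq|\xi_d|\leq4\}$, and satisfies
$\|\widehat G\|_{C^{k_0}}\leq1$. Set
\[
g(y)=\chi_{\{|s|\leq1\}}G(\widetilde y/\eta),\qquad
b=\frac{\Delta(\log H+c_1)^2}{H^Q\eta}.
\]
Then
\[
|\Gamma(g)|\lesssim(b\,\Gamma(P))^{1/2}+b+\eta\Gamma(P).
\]
\end{lemma}

\begin{proof}
We use repeatedly the following form of integration by parts. If
$|\nabla\phi|\geq t$ and the higher derivatives of the real function $\phi$ are
$O(t)$ on the support of $a$, a subset of a fixed compact set, then
$\int ae^{i\phi}=O((1+t)^{-k}\|a\|_{C^k})$ for every $k$.

\emph{Step 1. The phase.} Consider centers $x=(\delta_Hn_0,\sigma+\log H)$,
with coordinates $(n_0,\sigma)$ in a small neighborhood $\mathcal X$ of the
origin. In these coordinates the metric does not depend on $H$. If
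$\widetilde y=(n,s)$ and $(v,z)=n_0^{-1}n$, then by (\ref{dist})
\begin{align*}
\Phi(x,y)&:=\log\Big(\frac4H\cosh^2\frac{\rho(x,y)}2\Big)\\
&=-\sigma-s+\log\Big(\Big(e^\sigma+\frac{e^s}H+\frac{|v|^2}4\Big)^2+|z|^2\Big).
\end{align*}
The sets $\{\Phi(x,\cdot)<t\}$ are balls centered at $x$. The derivatives of
$\Phi$ in $(n_0,\sigma)$ are bounded uniformly in $y$ and $H$. Also, $\Phi$ is
a smooth function of $(n_0,\sigma,\widetilde y,1/H)$ near the origin. When
$1/H=0$, $n_0=(v_0,z_0)$ and $n=(v_1,z_1)$, its Taylor polynomial of degree two
is
\begin{equation}\label{taylor}
\sigma-s+\frac12|v_1-v_0|^2+|z_1-z_0|^2.
\end{equation}

Let $\Omega$ be the set of the $y$ such that $\widetilde y$ lies in a small
fixed neighborhood of the origin, so that $\mu(\Omega)\approx H^Q$. We claim
that, for $x\in\mathcal X$, $y\in\Omega$ and $|\Phi(x,y')|\leq1$,
\begin{equation}\label{nondeg}
|\Phi(x,y')-\Phi(x,y)|+|\nabla_x\Phi(x,y')-\nabla_x\Phi(x,y)|\gtrsim
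\min(1,|\widetilde y'-\widetilde y|).
\end{equation}
Indeed, $-\nabla_x\Phi/|\nabla_x\Phi|$ is the direction of the geodesic from $x$
to $y'$, and $|\nabla_x\Phi|=\tanh(\rho/2)\approx1$. Hence the map
\[
y'\mapsto\big(\Phi,\nabla_x\Phi/|\nabla_x\Phi|\big)\in\R\times S^{d-1}
\]
is injective on $\M\setminus\{x\}$. By (\ref{taylor}) its differential in
$\widetilde y'$ is invertible at the origin. So, uniformly in $x$ and in large
$H$, it is bi-Lipschitz on a fixed neighborhood of the origin, whose image
contains a fixed neighborhood of the image of $\Omega$. By injectivity all the
other points are mapped outside the latter neighborhood. This proves
(\ref{nondeg}).

\emph{Step 2. A superposition of spherical shells.} For $y\in\Omega$ define
$\zeta\in\R^d$ by $\widetilde y'=\widetilde y\cdot(\eta\zeta)$, the product
being that of $S$. If $\eta|\zeta|$ is bounded, then
\[
\eta^{-1}(\Phi(x,y')-\Phi(x,y))=\zeta\cdot\Xi(x,y)+\eta\mathcal R,
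\]
where $\Xi$ is smooth, and $\mathcal R$ and its derivatives in $x$ are
$O(|\zeta|^2)$. By (\ref{taylor}), when $\sigma$, $\widetilde y$ and $1/H$
vanish we have $\Xi=(-v_0,-2z_0,-1)+O(|n_0|^2)$. Therefore, if $\sigma$,
$\widetilde y$, $1/H$ and $c_0$ are small enough, the map
$(n_0,\lambda)\mapsto\lambda\Xi$ is a diffeomorphism from a set where $n_0$ is
small and $1/2<|\lambda|<8$ onto a neighborhood of the support of
$\widehat G$. On this set let $a(x,\lambda,y)$ be the product of
$(2\pi)^{-d}\widehat G(\lambda\Xi)$, of the absolute value of the Jacobian, and
of a fixed bump function of $\sigma$ with small support and integral one.
Elsewhere let $a=0$. By Fourier inversion,
\[
\iint a\,e^{i\lambda\zeta\cdot\Xi}\,dx\,d\lambda=G(\zeta),\qquad
dx=dn_0\,d\sigma.
\]
Fix $\varphi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$, and set
\[
\mathcal K(y,y')=\iint a(x,\lambda,y)\,\varphi(\Phi(x,y'))\,
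e^{i\lambda(\Phi(x,y')-\Phi(x,y))/\eta}\,dx\,d\lambda.
\]
If $\eta|\zeta|\leq c_2$, a small constant, then $\varphi=1$ in this integral
and
\[
\mathcal K(y,y')-G(\zeta)=i\eta\int_0^1\iint a\,\lambda\mathcal R\,
e^{i\lambda(\zeta\cdot\Xi+t\eta\mathcal R)}\,dx\,d\lambda\,dt.
\]
The gradient of the phase in $(n_0,\lambda)$ has size at least $c|\zeta|$, so
the right hand side is $O(\eta(1+|\zeta|)^{-2d-2})$. If $\eta|\zeta|>c_2$, then
$G(\zeta)$ satisfies this bound by itself, and $\mathcal K=O(\eta^{d+1})$ by
(\ref{nondeg}). Moreover $\mathcal K=0$ unless $y'$ lies in a ball
$B^*\supset\Omega$ of radius $\log H+c_1$. Hence
\[
|\mathcal K(y,y')-g(y^{-1}y')|\lesssim\eta\,m_P(y^{-1}y')
+\eta^{d+1}\chi_{B^*}(y').
\]
We have $\E\,\nu(B^*)^2\lesssim H^{2Q}+\Delta(\log H+c_1)^2$, and
$H^Q\eta^d\lesssim\Gamma(P)$ by Lemma \ref{boxes}. So (\ref{Gamma}) gives
\begin{equation}\label{approx}
\Big|\mu(\Omega)\Gamma(g)-\E\int_\Omega\int_\M\mathcal K\,d\nu\,d\nu\Big|
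\lesssim H^Q(\eta\Gamma(P)+b).
\end{equation}

\emph{Step 3. The main term.} The double integral in (\ref{approx}) equals
$\iint T_1T_2\,dx\,d\lambda$, over $x\in\mathcal X$ and
$1/2<|\lambda|<8$, where
\[
T_1=\int_\Omega a\,e^{-i\lambda\Phi(x,y)/\eta}d\nu(y),\qquad
T_2=\int_\M\varphi(\Phi(x,y'))e^{i\lambda\Phi(x,y')/\eta}d\nu(y').
\]
Expanding the square and integrating by parts with (\ref{nondeg}),
\[
\E\iint|T_1|^2dx\,d\lambda\lesssim
\E\int_\Omega\int_\Omega m_P(y^{-1}y')\,d\nu(y')\,d\nu(y)\lesssim H^Q\Gamma(P).
\]
Next let $r(t)$ be the radius of the ball $\{\Phi(x,\cdot)<t\}$. Then
\[
T_2=\int\varphi(t)e^{i\lambda t/\eta}\,dV(r(t))
-\int\Big(\varphi'(t)+\frac{i\lambda}\eta\varphi(t)\Big)e^{i\lambda t/\eta}
D_{r(t)}(x)\,dt.
\]
The derivatives of $V(r(t))$ are $O(H^Q)$, so the first term is
$O(\eta^{d+1}H^Q)$. Applying Plancherel's theorem in $\lambda$ to the second,
\[
\E\iint|T_2|^2dx\,d\lambda\lesssim\eta^{2d+2}H^{2Q}
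+\frac{\Delta(\log H+c_1)^2}\eta\lesssim H^Q(\eta^2\Gamma(P)+b).
\]
The lemma follows from (\ref{approx}) and the Cauchy--Schwarz inequality.
\end{proof}

We shall iterate this estimate about $\log H$ times, so we cannot afford to lose
a constant factor at each step. For this reason we replace boxes by smooth
weights. Let $f\neq0$ be a real, even Schwartz function with spectrum in
$[-1/2,1/2]$, and let
\[
K(t)=\int_t^{+\infty}uf(u)^2du.
\]
Then $K$ is a positive, even Schwartz function, it decreases on $[0,+\infty)$,
and its spectrum lies in $[-1,1]$. For $P=P(a_1,a_2,\eta)$ we set
\[
\En(P)=\frac1\eta\,\Gamma\Big(\chi_{\{|s|\leq1\}}K\Big(\frac s\eta\Big)
\prod_{k=1}^pK\Big(\frac{v_k}{a_1}\Big)\prod_{k=1}^qK\Big(\frac{z_k}{a_2}\Big)
\Big).
\]
This quantity is nondecreasing in $a_1$ and in $a_2$. By Lemma \ref{boxes},
\begin{equation}\label{diag}
\En(P)\approx\eta^{-1}\Gamma(P)\gtrsim\eta^{-1}.
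\end{equation}
Finally we set
\[
\beta(H,\eta)=\frac{\Delta(\log H)}{H^{Q/2}\eta}.
\]

\begin{lemma}\label{step}
There are constants $\gamma$ and $C_0$ with the following property. Let
$P=P(a_1,a_2,\eta)$ and $P^-=P(a_1,a_2,\eta/2)$. Assume that
$1\leq M\leq1/\eta$, $H\geq C_0M^2$ and
\[
1\leq\frac{a_1}{H^{1/2}\eta}\leq M,\qquad1\leq\frac{a_2}{H\eta}\leq M.
\]
Then
\[
\En(P^-)^{1/2}\leq(1+CM^{-2}+CM^\gamma\eta)\En(P)^{1/2}
+CM^\gamma\beta(H,\eta).
\]
\end{lemma}

\begin{proof}
The difference $\En(P^-)-\En(P)$ is obtained from the definition of $\En(P)$ by
replacing $K(s/\eta)$ with $\psi(s/\eta)$, where $\psi(t)=2K(2t)-K(t)$. The
function $\widehat\psi(\xi)=\widehat K(\xi/2)-\widehat K(\xi)$ is supported in
$[-2,2]$ and vanishes to second order at the origin. A dyadic partition of
unity in $\xi$ therefore gives
\[
\psi(t)=M^{-3}\psi_*(t/M)+\sum_{1\leq2^i\leq M}\psi_i(2^{-i}t),
\]
where $\psi_*$ and the $\psi_i$ lie in a bounded set of Schwartz functions, and
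$\widehat\psi_i$ is supported in $1\leq|\xi|\leq4$. Let $P'=P(a_1,a_2,M\eta)$.
By Lemma \ref{boxes} we have $\Gamma(P')\lesssim M\Gamma(P)$, so the
contribution of $\psi_*$ is $O(M^{-2}\En(P))$.

To the term with $\psi_i$ we apply Lemma \ref{band} with $\eta'=2^i\eta$ and
$H'=cH/M^2$. The corresponding function is
\[
G(\zeta)=\psi_i(\zeta_d)\prod_{k\leq p}K(t_1\zeta_k)\prod_{p<k<d}K(t_2\zeta_k),
\qquad t_1=\frac{H'^{1/2}\eta'}{a_1},\quad t_2=\frac{H'\eta'}{a_2}.
\]
Both $t_1$ and $t_2$ lie in $[cM^{-3},c^{1/2}]$. If $c$ is small and $C_0$ is
large, then $\widehat G$ has the required support, $H'\geq H_*$ and
$\log H'+c_1\leq\log H$. Also, $\|\widehat G\|_{C^{k_0}}$ is bounded by a power
of $M$, and the box in Lemma \ref{band} is contained in $P'$. Summing over $i$
and writing $\beta=\beta(H,\eta)$, we obtain for a suitable $\gamma$
\[
\En(P^-)\leq(1+CM^{-2}+CM^\gamma\eta)\En(P)
+CM^\gamma(\beta\En(P)^{1/2}+\beta^2).
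\]
This implies the claim.
\end{proof}

\begin{proposition}\label{path}
Let $0<\eta_0\leq1$, $\eta_j=2^{-j}\eta_0$ and $M_j=\min(j+1,J-j)$. Let
$H_0,\ldots,H_J\geq C_0J^2$ satisfy $H_{j+1}\leq2H_j$, and let
$P_j=P(H_j^{1/2}\eta_j,H_j\eta_j,\eta_j)$. Then
\[
\eta_J^{-1/2}\lesssim\En(P_0)^{1/2}+\sum_{j=0}^{J-1}M_j^\gamma\beta(H_j,\eta_j).
\]
If $\eta_0=1$, then
$\En(P_0)^{1/2}\lesssim H_0^{Q/2}+H_0^{-Q/2}\Delta(\log H_0+C)$.
\end{proposition}

\begin{proof}
The horizontal sides of $P_j$ do not increase with $j$, so
$\En(P_{j+1})\leq\En(P_j^-)$. Apply Lemma \ref{step} to $P_j$ with $M=M_j$. The
sums $\sum M_j^{-2}$ and $\sum M_j^\gamma\eta_j$ are bounded independently of
$J$, and so is the product of the factors in front of $\En(P_j)^{1/2}$. The
first claim now follows from (\ref{diag}) applied to $P_J$. If $\eta_0=1$, then
by (\ref{dist}) the box $P_0$ lies in the ball of radius $\log H_0+C$ centered
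at $(0,\log H_0)$. The second claim then follows from Lemma \ref{boxes}.
\end{proof}

We now have all the ingredients for the lower bounds.

\begin{proof}[Proof of Theorem \ref{Thm1} i)]
Write $V=V(R)$ and $\Delta=\Delta(\nu,R)$. For some fixed $r\leq2$ the number
$V(r)$ is not an integer, so $\Delta\gtrsim1$. Hence we may assume that $R$ is
large. We may also assume that $\Delta\leq V/2$ and, by Lemma \ref{invariant},
that $\nu$ is $S$-invariant. Apply Proposition \ref{path} with $\eta_0=1$ and
\[
H_j=\min(2^jH_0,e^R),
\]
where $H_0^Q=V^{1/3}$ if $Q\geq2$, and $H_0=V^{1/2}$ if $Q=1$. As long as
$J\lesssim R$, we obtain
\[
2^{J/2}\lesssim H_0^{Q/2}+\Delta H_0^{-Q/2}\sum_{j=0}^{J-1}M_j^\gamma2^{j(1-Q/2)}
+\Delta V^{-1/2}2^J.
\]
Choose $J$ so that $2^J$ is a large constant times $H_0^Q$. Then the first term
on the right can be absorbed on the left.

If $Q>2$, the sum is bounded and we get $V^{1/6}\lesssim\Delta V^{-1/6}$. If
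$Q=2$, that is for $H^3(\R)$ and $H^2(\mathbb C)$, the sum is $O(R^{\gamma+1})$
and we get the same inequality with this extra factor. If $Q=1$, that is for
$H^2(\R)$, the sum is $O(2^{J/2})$ and we get $V^{1/4}\lesssim\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2} i)]
We argue by contradiction, and again we may assume that $\nu$ is $S$-invariant.
Observe that $Q(\theta-1/2)=-q/(2q+2)$.

Suppose first that $p=0$, so that $Q=q$, and that
$\Delta(r)\leq\varepsilon V(r)^\theta$ for all large $r$. Apply Proposition
\ref{path} with $\eta_0=1$, $H_0$ large, $H_j=2^jH_0$ and $2^J\approx AH_0^q$,
where $A\geq1$. We have
\[
\beta(H_j,\eta_j)\lesssim\varepsilon2^jH_j^{-q/(2q+2)}.
\]
The right hand side grows geometrically in $j$, and for $j=J$ it is
$O(\varepsilon AH_0^{q/2})$. Hence $A^{1/2}\lesssim1+\varepsilon A$. This is
false if $A$ is large and $\varepsilon=1/A$.

Now let $\M$ be arbitrary, and suppose that $\Delta(r)=O(V(r)^{\theta'})$. Set
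$\delta=Q(\theta-\theta')$; we may assume that $0<\delta<1/4$. Then
\begin{equation}\label{beta}
\beta(H,\eta)\leq C_\nu H^{-\frac q{2q+2}-\delta}\eta^{-1}.
\end{equation}
We first estimate $e(X)=\En(P(1,X,1/X))$. Let $T$ be a power of $2$ and let $X$
be large in terms of $T$. By Lemma \ref{boxes},
\[
\En(P(1,TX,1/X))\lesssim T^qe(X).
\]
Halve the height of this box $\log_2T$ times, using Lemma \ref{step} with
$H=X^2$ and $M=T^2$ at each step. The product of the factors is bounded
independently of $T$. By (\ref{beta}), each value of $\beta$ is at most
$C_{\nu,T}X^{1/(q+1)}\leq C_{\nu,T}X^{q/2}$. Therefore
\[
e(TX)^{1/2}\leq CT^{q/2}e(X)^{1/2}+C_{\nu,T}X^{q/2},
\]
with $C$ independent of $T$. Fix $T$ such that $\max(C,2)\leq T^{\delta/2}$. By
induction, $e(X)=O(X^{q+\delta})$ as $X$ runs through the powers of $T$.

For these $X$ apply Proposition \ref{path} with $\eta_0=1/X$, $H_j=X/\eta_j$
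and $\eta_J\approx X^{-q-2\delta}$. Then $P_0=P(1,X,1/X)$. The bound
(\ref{beta}) grows geometrically in $j$. Since $H_J\gtrsim X^{q+1}$, for $j=J$
it is
\[
O\big(X^{-q/2-(q+1)\delta+q+2\delta}\big)=O(X^{q/2}).
\]
We obtain $X^{q/2+\delta}=O(X^{q/2+\delta/2})$, which is absurd.
\end{proof}

\section{Configurations with small discrepancy}

Both upper bounds come from one construction, which depends on an integer $L$,
the number of points on each vertical segment.

\begin{theorem}\label{Thm3}
For every integer $L\geq1$ there are a random configuration $\nu$ and a
deterministic configuration $\nu'$ such that, for all $R\geq2$,
\[
\Delta(\nu,R)\lesssim L+\Big(\frac{V(R)}L\Big)^{1/2},\qquad
\Delta(\nu',R)\lesssim RL+R^{1/2}\Big(\frac{V(R)}L\Big)^{1/2}+R^3.
\]
When $L=1$, the quantity $(V(R)/L)^{1/2}$ can be replaced by $V(R)^\theta$ in
both estimates.
\end{theorem}

Theorem \ref{Thm2} ii) is the case $L=1$, together with Lemma \ref{invariant}.
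It contains Theorem \ref{Thm1} ii) for $H^2(\R)$, where $\theta=1/4$. For the
other spaces take $L\approx V(R)^{1/3}$ in the first estimate and
$L\approx(V(R)/R)^{1/3}$ in the second.

The deterministic configuration has to satisfy infinitely many conditions, on
all scales. The following lemma replaces the usual union bound.

\begin{lemma}\label{signs}
Let $\mathcal P_1,\mathcal P_2,\ldots$ be partitions of a countable set into
finite sets, each partition coarser than the previous one. For every
$E\in\mathcal P_t$ let $\mathcal F_E$ be a family of at most $e^{At}$ vectors in
$\R^E$. Then there is a choice of signs $\epsilon$ on the whole set such that
\begin{equation}\label{good}
|\langle\epsilon,a\rangle|\leq2((A+3)t)^{1/2}|a|\qquad\text{for all }t,\
E\in\mathcal P_t,\ a\in\mathcal F_E.
\end{equation}
\end{lemma}

\begin{proof}
Let $k_t=\prod_{i=1}^t(1-2^{-i-1})^{-1}\leq2$. We construct by induction, for
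each $E\in\mathcal P_t$, a symmetric random vector $\epsilon\in\{\pm1\}^E$ with
two properties. It satisfies all the conditions (\ref{good}) of level at most
$t$ inside $E$, and
\[
\E e^{\langle\epsilon,a\rangle}\leq e^{k_t|a|^2/2}\qquad\text{for all }
a\in\R^E.
\]
Join independent vectors of level $t-1$, or independent signs if $t=1$. The
result satisfies the last inequality with $k_{t-1}$. By Chernoff's bound, the
event $\mathcal A$ that (\ref{good}) holds for all $a\in\mathcal F_E$ has
probability $\pi\geq1-2e^{-3t}\geq1-2^{-t-1}$. Condition on $\mathcal A$, which
is a symmetric event. With $Y=\langle\epsilon,a\rangle$, Bernoulli's inequality
gives
\[
\E(e^Y\mid\mathcal A)=\E(\cosh Y\mid\mathcal A)\leq1+\frac{\E\cosh Y-1}\pi
\leq(\E\cosh Y)^{1/\pi}\leq e^{k_t|a|^2/2}.
\]
This completes the induction. So for each $t$ all the conditions of level at
most $t$ can be satisfied, and a diagonal argument concludes the proof.
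\end{proof}

We shall use dyadic cubes in $N$, as in \cite{C}. Let $Z_0$ be a maximal
$1$-separated subset of $N$, and let $Z_t$ be a maximal $2^t$-separated subset
of $Z_{t-1}$. Attach each point of $N$ to a nearest point of $Z_0$, and each
point of $Z_{t-1}$ to a nearest point of $Z_t$. This defines nested partitions
$\mathcal P_t$ of $N$ into sets of diameter $O(2^t)$, and a ball of radius $2^t$
meets $O(1)$ sets of $\mathcal P_t$.

\begin{proof}[Proof of Theorem \ref{Thm3}]
We construct a configuration $\nu_0$ in $\Sigma$ and add up its left translates
by the elements $g_k=(0,k)$, $k\in\Z$. The corresponding translates of $\mu_0$
add up to $\mu$. Hence, for $B=B_r(x)$,
\begin{equation}\label{layers}
D_r(x)=\sum_k(\nu_0-\mu_0)(g_k^{-1}B),\qquad h(g_k^{-1}B)=e^{-k/2}h(B).
\end{equation}
By Lemma \ref{slab}, if $r\leq R$ only $O(R)$ terms appear, and their values of
$h$ form a geometric progression in $[1,Ce^R]$. So it is enough to estimate
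$(\nu_0-\mu_0)(B)$ in terms of $h=h(B)$.

\emph{The construction.} Define $\ell$ by $c_\omega\ell^Q=L$, and let $\Lambda$
be as in Lemma \ref{quad}. Its points will be called sites. For $j\geq0$, split
the sites with a given coordinate $v$ into dyadic blocks of $2^j$ sites. We do
this so that the coordinates $z$ in a block differ by $O(\ell2^{j/q})$, and each
block of level $j+1$ is the union of two blocks of level $j$. The intervals of
level $j$ are the $2^jL$ half open intervals of equal length that partition
$[0,1)$.

Place $L$ particles at each site. At stage $j$ every particle holds an interval
of level $j$, in such a way that, in each block of level $j$, each interval is
held by exactly one particle. At stage $0$ this determines the assignment. To
pass from stage $j$ to stage $j+1$, consider a block of level $j+1$ and an
interval $I$ of level $j$. We call such a pair a switch. Exactly two particles
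of the block hold $I$, say at the sites $n'$ and $n''$. According to a sign
$\epsilon$ attached to the switch, the first receives the lower half $I^-$ and
the second the upper half $I^+$, or conversely. The closures of the intervals
held by a particle at the site $n$ shrink to a point $u$. We put this particle
at $(n,s)$, where $s\in[0,2]$ and $\tau(s)=u$. This defines $\nu_0$.

In the random construction the translate $\Lambda$ is uniformly distributed, and
all the signs are independent and uniform. Then $\E\nu_0=\mu_0$.

\emph{Small values of $h$.} Fix a large constant $C_1$, so that
$C_1\ell\geq4h_0$, and let $h\leq C_1\ell$. By Lemma \ref{quad}, both $\nu_0(B)$
and $\mu_0(B)$ are $O(L)$, whatever the signs. In the random case it follows
that
\[
\E|(\nu_0-\mu_0)(B)|^2\leq\E\,\nu_0(B)^2\lesssim L\mu_0(B)\lesssim Lh^Q.
\]
These terms contribute to (\ref{layers}) at most $O(RL)$ for any signs, and
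$O(L)$ in mean square.

\emph{Large values of $h$.} Let $h\geq C_1\ell/4$ and $W=W_B$. For an interval
$I$ let $f_I(w)=|I\cap[0,w)|/|I|$. Let $F_j$ be the sum of $f_I(W(n))$ over all
particles, where $n$ is the site and $I$ the interval held at stage $j$. Call a
particle undecided if $0<W(n)\in I$, and let $U_j$ be the number of undecided
particles at stage $j$. By Lemma \ref{slab} ii),
\begin{equation}\label{count}
\nu_0(B)\leq F_j+U_j,\qquad\nu_0(\overline B)\geq F_j-U_j.
\end{equation}
Since $F_0=L\sum_nW(n)$, Lemma \ref{quad} gives
\begin{equation}\label{start}
|F_0-\mu_0(B)|\lesssim L\ell/h,\qquad U_0\lesssim(h/\ell)^Q.
\end{equation}
Let $\epsilon_j$ be the vector of the signs used after stage $j$. Then
\begin{equation}\label{incr}
F_{j+1}=F_j+\langle\epsilon_j,a_j\rangle,\qquad
U_{j+1}=\frac12U_j+\langle\epsilon_j,a_j'\rangle,
\end{equation}
where the vectors $a_j$ and $a_j'$ depend only on the previous stages. Their
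entries at a switch are $\phi(W(n'))-\phi(W(n''))$, with
\[
\phi=\frac12(f_{I^-}-f_{I^+})\quad\text{for }a_j,\qquad
\phi=\frac12(\chi_{I^-}-\chi_{I^+})\chi_{(0,1]}\quad\text{for }a_j'.
\]
These entries have size at most $1$, and they vanish unless one of the two
particles is undecided. The first function $\phi$ has Lipschitz constant
$2^jL$, and $|W(n')-W(n'')|\lesssim\ell2^{j/q}/h$ by Lemma \ref{slab} i).
Therefore
\begin{equation}\label{norms}
|a_j'|^2\leq U_j,\qquad|a_j|^2\lesssim\lambda_j^2U_j,\qquad
\lambda_j=\min\big(1,L\ell2^{j(q+1)/q}/h\big).
\end{equation}
Set
\[
Y(h)=(h/\ell)^{Q/2}\sum_{j\geq0}\lambda_j2^{-j/2}.
\]
We always have $Y(h)\lesssim(h^Q/L)^{1/2}$. If $L=1$, the terms of the sum decay
geometrically on both sides of $2^j\approx h^{q/(q+1)}$, so that
\[
Y(h)\lesssim h^{\frac Q2-\frac q{2q+2}}=h^{Q\theta}.
\]

\emph{Random signs.} Condition on $\Lambda$. By (\ref{incr}), $F_j$ is a
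martingale and $\E U_j=2^{-j}U_0$. Almost surely $\nu_0(\partial B)=0$, so
$F_j\to\nu_0(B)$ in mean square by (\ref{count}). By (\ref{norms}),
\[
\E|\nu_0(B)-F_0|^2=\sum_j\E|a_j|^2\lesssim Y(h)^2.
\]
Together with (\ref{start}), this bounds the mean square norm of
$(\nu_0-\mu_0)(B)$ by $C(L\ell/h+Y(h))$. Summing in (\ref{layers}) gives the
estimates for the random configuration.

\emph{Deterministic signs.} We choose $\epsilon_0,\epsilon_1,\ldots$ in this
order. At stage $j$ consider all the balls $B\in\mathcal B_i$ with
$2^i\geq C_1\ell/2$ and $j<Qi$. Locate each switch at its site $n'$. The nonzero
entries of the vectors $a_j$ and $a_j'$ of such a ball are located within
distance $2^t$ of its point $n_0$, where $t=C_2i$ for a fixed integer $C_2$.
Thus they lie in $O(1)$ cubes of $\mathcal P_t$. By Lemma \ref{slab} iii), each
cube is involved in this way with at most $e^{At}$ balls. Apply Lemma
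\ref{signs} to the restrictions of the vectors to the cubes. We obtain
$\epsilon_j$ such that, for all these balls,
\[
|\langle\epsilon_j,a_j\rangle|\lesssim i^{1/2}|a_j|,\qquad
|\langle\epsilon_j,a_j'\rangle|\lesssim i^{1/2}|a_j'|.
\]
By (\ref{incr}) and (\ref{norms}) we have
$U_{j+1}^{1/2}\leq(U_j/2)^{1/2}+Ci^{1/2}$. Hence, with $J=Qi$,
\[
U_j^{1/2}\lesssim2^{-j/2}U_0^{1/2}+i^{1/2}\qquad(j\leq J).
\]
It follows that $U_J\lesssim i$ and that
\[
|F_J-F_0|\lesssim i^{1/2}\sum_{j<J}\lambda_jU_j^{1/2}\lesssim i^{1/2}Y(h)+i^2.
\]
Now let $B$ be any ball that meets $\Sigma$ and has $h>C_1\ell$. Enclose it
between the balls $B'$ and $B''$ of Lemma \ref{slab} iii). By (\ref{count}) and
(\ref{start}) for these two balls,
\[
|(\nu_0-\mu_0)(B)|\lesssim\frac{L\ell}h+(\log h)^{1/2}Y(h)+(\log h)^2.
\]
Summing in (\ref{layers}) gives the estimates for the deterministic
configuration.
\end{proof}

\end{document}
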